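\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
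\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\syn}{\mathrm{Syn}}
\newcommand{\Nyg}{\mathcal N}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\lb}{\mathrm{lb}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\tN}{\widetilde N}
\newcommand{\WW}{\mathbb W}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}

\begin{document}

\title{Ekedahl's equivalence over an arbitrary $p$-adic base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ekedahl's equivalence identifies $F$-gauges over a perfect field with
complete complexes over the Raynaud ring. Zhang showed that it is
symmetric monoidal and found an analogue over $\Zp$. We extend it to
every $p$-complete animated ring $A$. We construct a Raynaud algebra
$R_A$ and a star product of its modules, and prove that $F$-gauges over
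$A$ with weights bounded below are symmetric monoidally equivalent to
complete $R_A$-modules with grading bounded below. Perfect $F$-gauges
correspond to coherent modules. No bound is needed if $A$ is
$F$-finite, and for excellent rings this condition is also necessary.
In characteristic $p$ the target is the category of modules over the
derived de Rham--Witt complex for Ekedahl's star product. For regular
$\Fp$-algebras it is described by an ordinary ring with explicit
generators and relations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field of characteristic $p$, and let $R$ be its
Raynaud ring, the graded ring generated over $W(k)$ by the operators
$F$, $V$ and $d$ of the de Rham--Witt complex \cite{IR}. Ekedahl
compared complexes of $R$-modules with complexes of $F$-gauges
\cite{Eke86}. Zhang \cite[Theorem~A]{Zha} refined the comparison to a
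symmetric monoidal equivalence
\begin{equation}\label{eq:zhang}
 T_{\mathrm{dRW}}:\bigl(\Dqc(k^{\syn}),\otimes\bigr)
 \xrightarrow{\ \sim\ }\bigl(\widehat D(R),\widehat\star^L\bigr),
 \qquad \Perf(k^{\syn})\simeq D^b_c(R).
\end{equation}
Here $\widehat D(R)$ consists of the complete complexes and
$\widehat\star^L$ is Ekedahl's completed star product. The category
$D^b_c(R)$ consists of the bounded complete complexes whose reduction
to level one, which is the Hodge fibre of the corresponding $F$-gauge,
has finite-dimensional total cohomology. More recently, Zhang showed
that $F$-gauges over $\Zp$ are equivalent to complete graded modules
over a graded $\mathbb E_1$-algebra \cite{ZhaAbs}.

Prismatic $F$-gauges exist over every $p$-adic base, and we extend the
equivalence to this generality. To a derived $p$-complete animated ring
$A$ we attach a graded algebra $\WW_A$, which plays the role of the
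absolute de Rham--Witt complex, and a graded $\mathbb E_1$-ring $R_A$,
the \emph{Raynaud algebra}. It has the classical normal form
\[
 R_A\simeq\bigoplus_{j>0}\bigl(V^j\WW_A\oplus dV^j\WW_A\bigr)\oplus
 \bigoplus_{j\geq0}\bigl(\WW_AF^j\oplus\WW_AF^jd\bigr),
\]
and $R_k=R$. The $\infty$-category $D(R_A)$ of graded modules carries a
star product with unit $\WW_A$.

A module $M$ is \emph{left bounded} if $M^n=0$ for $n\ll0$. Such a
module is \emph{complete} if every $M^n$ is derived complete for $p$ and
for $V$. For other modules one also requires completeness for the class
$v_1$, which is automatic in characteristic $p$
(Definition~\ref{def:complete}). An $F$-gauge is \emph{left bounded} if
its weights are bounded below (Definition~\ref{def:weights}); perfect
$F$-gauges have this property. We mark both conditions by the
superscript $\lb$.

\begin{thmletter}[Ekedahl's equivalence over any base;
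Theorems~\ref{thm:main} and~\ref{thm:perfect}]\label{A}
For every derived $p$-complete animated ring $A$ there is a symmetric
monoidal equivalence
\[
 \sT:\bigl(\Dqc^{\lb}(A^{\syn}),\otimes\bigr)\xrightarrow{\ \sim\ }
 \bigl(\widehat D^{\lb}(R_A),\widehat\star\bigr),
\]
compatible with Breuil--Kisin twists and base change. It identifies
$\Perf(A^{\syn})$ with the coherent $R_A$-modules. If $A$ is
$F$-finite, then $\sT$ is a symmetric monoidal equivalence
$\Dqc(A^{\syn})\simeq\widehat D(R_A)$.
\end{thmletter}

We call $A$ \emph{$F$-finite} if the Frobenius of $\pi_0(A)/p$ is finite.
Examples are the algebras topologically of finite type over a perfectoid
ring or over the integers of a finite extension of $\mathbb Q_p$. No
smoothness, flatness or noetherian hypothesis is made, and $p=2$ is
allowed. A complete left bounded module is \emph{coherent} if its
derived quotient by $V$ is dualizable and its fibres over perfect fields
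are bounded (Definition~\ref{def:coherent}).

\medskip
\noindent\textbf{Characteristic $p$.}
Over $\Fp$ the target can be described in classical terms. Let $R$ be
the Raynaud ring of $\Fp$. Let $LW\Omega_A$ be the commutative algebra
in $\widehat D(R)$ obtained from the de Rham--Witt complexes of
polynomial rings by left Kan extension.

\begin{thmletter}[De Rham--Witt modules; Theorem~\ref{thm:charp} and
Proposition~\ref{prop:regular}]\label{B}
For every animated $\Fp$-algebra $A$ there is a symmetric monoidal
equivalence
\[
 \Dqc^{\lb}(A^{\syn})\simeq
 \Mod_{LW\Omega_A}\bigl(\widehat D^{\lb}(R),\widehat\star^L\bigr).
\]
If $A$ is regular noetherian, the right side is the category of complete
left bounded complexes of graded modules over the ordinary ring
$\mathcal R_A$ generated over $\Zp$ by $W\Omega_A$ and $R$, subject to
\begin{equation}\label{eq:relations}
\begin{aligned}
 F\cdot\omega&=F(\omega)\cdot F,&\qquad
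 V\cdot\omega\cdot F&=V(\omega),\\
 \omega\cdot V&=V\cdot F(\omega),&
 d\cdot\omega&=d(\omega)+(-1)^i\omega\cdot d
\end{aligned}
\end{equation}
for $\omega\in W\Omega^i_A$. If $A$ is $F$-finite, both statements hold
without left boundedness.
\end{thmletter}

\noindent\textbf{Why a bound on the weights is needed.}
The last assertion of Theorem~\ref{A} is false for general $A$, even
for fields.

\begin{thmletter}[Unbounded weights; Theorem~\ref{thm:sharp}]\label{C}
If $\pi_0(A)/p$ has a residue field $\kappa$ with
$[\kappa:\kappa^p]=\infty$, then $\sT(E)=0$ for some nonzero $F$-gauge
$E$ over $A$. If $\pi_0(A)/p$ is a Nagata ring, for instance an
excellent ring, then $\sT:\Dqc(A^{\syn})\to\widehat D(R_A)$ is an
equivalence if and only if $A$ is $F$-finite.
\end{thmletter}

We do not determine the exact condition outside the Nagata case. Nor do
we give generators and relations for $R_A$ in mixed characteristic,
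where its multiplication and the star product are defined geometrically.

\medskip
\noindent\textbf{Where the Raynaud algebra comes from.}
The stack $A^{\syn}$ is the quotient by $\Z$ of a doubly infinite chain
of Nygaard stacks. The chain contains a nested sequence of divisors
$H_a$, permuted by $\Z$. The algebra $R_A$ consists of the maps between
their structure sheaves, and the star product is Day convolution.
Over a perfect field, the proof in \cite{Zha} rests on explicit
computations with the Raynaud ring and its finite reductions. We
replace these by two facts about the divisors. First, allowing poles
along $H_r$ cuts the chain off at level $r$
(Proposition~\ref{prop:poles}). Second, modulo $(p,v_1)$ only the simple
poles survive in the limit over $r$, and these are controlled by $V$
(Lemma~\ref{lem:tower}).

\medskip
\noindent\textbf{Related work.}
The closest results are those of Zhang for perfect fields \cite{Zha}
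and for $\Zp$ \cite{ZhaAbs}. The existence of an equivalence for
$A=\Zp$ is due to him. We do not use \cite{ZhaAbs}, compare its algebra
with $R_{\Zp}$, or treat its synthetic lift. Over a perfect field our
divisor $H_0$ is the $\infty$-Hodge stack of \cite{Zha}. We take from
that paper the description of $F$, $V$ and $d$ as a restriction, a
trace and a Bockstein, and the plan of computing the unit and then
proving conservativity. The equivalence \eqref{eq:zhang} is an input
to Theorems~\ref{B} and~\ref{thm:perfect}.

Chains of Nygaard filtrations and of Nygaard stacks appear in work of
Andriopoulos \cite{And} and of Lahoti and Manam \cite{LM}. Our quotient
by $V$ and our notion of completeness are modelled on the topological
Cartier modules of Antieau and Nikolaus \cite{AN}, whose synthetic
version is due to Antieau and Riggenbach \cite{AR}. The arguments of
\S\ref{sec:weights} adapt the analysis of Hodge--Tate gerbes by Bhatt
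and Lurie \cite{BL1,BL2}; see \cite{Sah} for a related affineness
theorem. Theorem~\ref{B} is in the spirit of Bloch's description of
crystals by de Rham--Witt connections \cite{Blo}. The use of an
infinite product of group schemes in Theorem~\ref{C} follows an idea of
Neeman \cite{Nee}.

\medskip
\noindent\textbf{Notation and conventions.}
Stacks are derived $p$-adic formal stacks for the fpqc topology. All
functors, quotients and zero loci are derived, unless stated otherwise.
Indexing is cohomological, and \emph{static} means concentrated in
degree zero. For a graded object, $M(a)^n=M^{n+a}$. A \emph{divisor}
$H$ is a line bundle $\cO(H)$ with a section, and $\cO_H$ is the cofibre
of $\cO(-H)\to\cO$. We put $K(H)=K\otimes\cO(H)$.

\section{The geometry of the Nygaard chain}

We recall the stacks in \S\ref{sec:recall} and construct the divisors
$H_a$ in \S\ref{sec:chain}. In \S\ref{sec:weights} we compute the
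cohomology of finite pieces of $H_0$. The hypotheses of
Theorem~\ref{A} enter through this computation.

\subsection{Nygaard stack and syntomic stack}\label{sec:recall}

The stack $A^{\Nyg}\to\Zp^{\Nyg}$ classifies maps from $A$ to the ring
stack $\Ga^{\Nyg}$, so pushouts of rings give fibre products of stacks.
We use the following facts.

\begin{enumerate}
\item[(N1)] \cite[\S\S5.3, 5.5, 6.1]{Bha}.
There are a map $t:L\to\cO$ from a line bundle on $\Zp^{\Nyg}$, a map
$\pi:\Zp^{\Nyg}\to\Zp^{\Delta}$ to the prismatization, and disjoint
affine open immersions $j_{\dR},j_{\HT}:\Zp^\Delta\to\Zp^{\Nyg}$. The
first is the locus $t\neq0$. We have $\pi j_{\dR}=\mathrm{id}$ and
$\pi j_{\HT}=\varphi$, and $j_{\HT}^*t$ is the Hodge--Tate ideal
$\cI\to\cO$, which is nilpotent on every test ring. Both opens pull back
to copies of $A^\Delta$ in $A^{\Nyg}$, and gluing these gives
$A^{\syn}$. The twist $\cO\{1\}$ is $L\otimes\pi^*\cO_\Delta\{1\}$,
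glued by
\begin{equation}\label{eq:BK}
 \cO_\Delta\{1\}\simeq\cI\otimes\varphi^*\cO_\Delta\{1\}.
\end{equation}
On the prism $(\Zp,(p))$ this isomorphism corresponds to the generator
$p$ of $\cI$.

\item[(N2)] \cite[\S\S6.11--6.12]{GM}, \cite[\S3.2]{MM}.
For a semiperfectoid animated ring $B$, the stack $B^{\Nyg}$ is
naturally the $(p,\cI)$-adic Rees stack of the Nygaard filtration on
$\Delta_B$. Here $\gr^n_{\Nyg}\Delta_B=0$ for $n<0$ and
$\gr^0_{\Nyg}\Delta_B=B$. A quasisyntomic cover induces a flat-locally
surjective map of Nygaard stacks, which is faithfully flat if both rings
are semiperfectoid.

\item[(N3)] \cite[\S\S5.5, 6.2]{Bha}.
For $\Zp^{\mathrm{cyc}}$ we have
$A_{\inf}=\Zp[q^{1/p^\infty}]^\wedge_{(p,q-1)}$. Put
$\xi_j=(q^{p^j}-1)/(q^{p^{j-1}}-1)$. The Nygaard stack is
\[
 \Spf\bigl(A_{\inf}[u,t]/(ut-\xi_0)\bigr)/\Gm,\qquad |u|=1,\quad|t|=-1,
\]
the map $\pi$ is the projection to $\Spf A_{\inf}$, and $\cI=(\xi_1)$.
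There is a class $v_1\in H^0(\Zp^{\syn},\cO\{p-1\}/p)$ which is a unit
multiple of $u^pt$ on this stack.

\item[(N4)] \cite[Proposition~5.3.7 and its proof]{Bha}.
Write $Y=Y_A$ for the locus $t=0$ in $A^{\Nyg}$. Then
$Y_{\Zp}=\mathbf V(L)/\mathbf V(L)^\sharp$, where $\mathbf V(L)$ is the
total space of $L$ over $B\Gm$ and $\sharp$ denotes the divided power
envelope of the zero section. Over $Y_{\Zp}$, the ring stack
$\Ga^{\Nyg}$ is the cone of a map to the Witt scheme $W$ with kernel
$\mathbf V(L)^\sharp$ and image $VW$.
\end{enumerate}

\begin{construction}[Coordinates]\label{con:coordinates}
Choose a map $P=\Zp[x_i:i\in J]^\wedge_p\to A$ such that $\pi_0(A)/p$ is
generated by the $x_i$ and by $p$-th powers. If $A$ is $F$-finite, we
take $J$ finite. Put
\[
 P_\infty=\Zp^{\mathrm{cyc}}[x_i^{1/p^\infty}:i\in J]^\wedge_p,
 \qquad A_\infty=A\widehat\otimes_PP_\infty .
\]
The terms of the \v Cech nerve of $A\to A_\infty$ are algebras over a
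perfectoid ring with semiperfect $\pi_0/p$, so they are semiperfectoid.
By (N2), the map $P_\infty^{\Nyg}\to P^{\Nyg}$ is affine and faithfully
flat, as one sees after base change along itself. The same then holds
for $A_\infty^{\Nyg}\to A^{\Nyg}$. Moreover $A^{\Nyg}\to P^{\Nyg}$ is
affine, since its base change $A_\infty^{\Nyg}\to P_\infty^{\Nyg}$ is a
map of Rees stacks.
\end{construction}

\subsection{The chain and its divisors}\label{sec:chain}

\begin{construction}[The Nygaard chain]\label{con:chain}
Take copies $N_j$ of $A^{\Nyg}$ for $j\in\Z$, and glue the Hodge--Tate
open of $N_j$ to the de Rham open of $N_{j+1}$. Call the result $\tN$.
Only consecutive charts meet. We write $N_{<r}$ and $N_{>r}$ for the
evident unions of charts, and $Y_j\subset N_j$ for the copy of $Y$. The
shift $\tau:N_j\to N_{j+1}$ generates a free action of $\Z$ with
quotient $A^{\syn}$, so
\[
 \Dqc(A^{\syn})\simeq\Dqc(\tN)^{h\Z}.
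\]
We use the same letter for an $F$-gauge and its pullback to $\tN$.

For $a\in\Z$, let $D_a$ be the divisor that is empty on $N_j$ for $j<a$,
is cut out by $t$ on $N_a$, and is cut out by
$(\varphi^{j-a-1}\pi)^*\cI$ on $N_j$ for $j>a$. These divisors agree on
the overlaps by (N1). Put
\[
 H_a=\sum_{b\geq a}D_b .
\]
The sum is finite on each chart. We have $\tau(H_a)=H_{a+1}\subset H_a$
and $H_a\cap N_a=Y_a$. Moreover $Y_j\subset H_a$ for $j\geq a$.
\end{construction}

\begin{lemma}[The divisors $H_a$]\label{lem:divisors}
\leavevmode
\begin{enumerate}
\item There are isomorphisms $\cO(-H_a)|_{H_a}\simeq\cO_{H_a}\{1\}$,
compatible with $\tau$. In the resulting trivialization of
$\cO(D_a)|_{H_{a+1}}$, the canonical section is $p$.
\item For $r\geq0$, the canonical section of $\cO(p^{r+1}H_r)$ vanishes
on $\cO_{H_0}/p$ over $N_{>r}$.
\item The canonical section of $\cO(D_r)$ vanishes on $\cO/(p,v_1)$ over
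$N_{>r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Everything is pulled back from $A=\Zp$, so we assume $A=\Zp$ and use the
flat cover (N3) of each chart. On $N_j$ with $j\geq a$, the equation of
$H_a$ is $t\xi_1\cdots\xi_{j-a}$. Modulo $p$ we have $\xi_i=(ut)^{p^i}$.
The ring $(A_{\inf}/p)[u,t]/(ut-\xi_0)$ is a domain, in which $v_1$ and
the equation of $H_a$ are nonzero and divide a power of $\xi_0$. Hence
$\cO_{H_a}/p$ and $\cO/(p,v_1)$ are structure sheaves of classical
stacks, and $H_a$ is a $p$-adic stack flat over $\Zp$. So (2) and (3)
can be checked on the cover of $N_j$ for $j>r$. There
$t(ut)^{p+\cdots+p^j}$ divides $(t\xi_{j-r})^{p^{r+1}}$ modulo $p$,
which gives (2). Likewise $u^pt$ divides $\xi_{j-r}$ modulo $p$, which
gives (3).

For (1) take $a=0$ and translate by $\tau$. The maps $\varphi^j\pi$ on
$N_j$ glue to $\psi:N_{\geq0}\to\Zp^\Delta$. Iterating \eqref{eq:BK}
gives
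\[
 \cO\{1\}\simeq\cO(-H_0)\otimes\psi^*\cO_\Delta\{1\}
\]
on each of these charts. These isomorphisms glue, because $\cO\{1\}$ is
itself glued by \eqref{eq:BK}.

We claim that $\psi|_{H_0}$ factors uniquely through the point
$\Spf\Zp\to\Zp^\Delta$ given by the Cartier--Witt divisor $p:W\to W$.
Over a $p$-torsion-free ring the Witt vectors are $p$-torsion-free, so
there is at most one isomorphism from a given Cartier--Witt divisor to
this one. As $H_0$ is flat over $\Zp$, the claim is flat local. On the
cover of $N_j$, the divisor $\psi$ is generated by
$\sum_{i<p}[q^{p^j}]^i$. The equation of $H_0$ divides
$\xi_0\cdots\xi_j$, hence $q^{p^j}-1$, so the generator equals $p$ on
$H_0$. This proves the claim.

A basis of $\cO_\Delta\{1\}$ over $\Spf\Zp$ now gives the isomorphism in
(1). Finally, $D_{-1}$ is cut out by $\psi^*\cI$ on $N_{\geq0}$. Its
trivialization on $H_0$ is pulled back from \eqref{eq:BK} on
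$(\Zp,(p))$, so the section is $p$.
\end{proof}

In particular $L|_Y\simeq\cO_Y\{1\}$. We also see from (N3) that $v_1$
is nilpotent modulo $p$ on every test ring, and that it vanishes on
$\Fp^{\syn}$.

\subsection{Weights and cohomology}\label{sec:weights}

\begin{definition}[Weights]\label{def:weights}
An object of $\Dqc(Y)$ has \emph{weights $\geq w$} if it lies in the
localizing subcategory generated by the $\cO_Y\{-n\}$ with $n\geq w$. An
object of $\Dqc(\tN)$ has weights $\geq w$ if its restriction to every
$Y_j$ does. An $F$-gauge is \emph{left bounded} if it has weights
$\geq w$ for some integer $w$. We call $w$ \emph{admissible} if
$w\in\Z$, or if $w=-\infty$ and $A$ is $F$-finite. By convention, every
object has weights $\geq-\infty$.
\end{definition}

\begin{proposition}[Cohomology of $Y$]\label{prop:Y}
Let $w$ be admissible.
\begin{enumerate}
\item On objects of weights $\geq w$, the functors
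$K\mapsto R\Gamma(Y,K\{n\})/p$ preserve colimits and are jointly
conservative. They vanish for $n<w$.
\item The complex $R\Gamma(Y,\cO\{n\})/p$ lies in degrees $\leq n$.
Every perfect complex on $Y$ has weights bounded below.
\end{enumerate}
\end{proposition}

\begin{proof}
Use Construction~\ref{con:coordinates}. By (N4), $\Ga^{\Nyg}\to\Ga$ is a
$\mathbf V(L)^\sharp$-gerbe over $Y_{\Zp}$, and the Teichm\"uller map is
a section. Together with $\mathbf V(L)\to Y_{\Zp}$, this gives a map
\[
 \mathbf V(L)\times\Spf P\longrightarrow Y_P,
\]
which is a torsor under a product of copies of $\mathbf V(L)^\sharp$
indexed by $J\sqcup\{*\}$. Let $h:U\to Y$ be its pullback. The degree of
divided power polynomials gives an exhaustive increasing filtration on
$h_*\cO$. Its zeroth piece is $\cO$, and its $j$-th graded piece is a
sum of copies of $\cO\{-j\}$. Since $Y\to Y_P$ is affine, the reduction
of $U$ modulo $p$ is $\Spec(C)/\Gm$ for a graded animated ring $C$.
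Write $K_C$ for the graded $C$-module defined by $K$. Then
\[
 K_C^n=R\Gamma(Y,K\{n\}\otimes h_*\cO)/p,
\]
and $K\mapsto K_C$ is conservative and preserves colimits.

\emph{The case $w=-\infty$.} Here $J$ is finite. The divided power
Poincar\'e lemma resolves $\cO$ by a finite complex of finite sums of
twists of $h_*\cO$. So $R\Gamma(Y,-)/p$ preserves colimits. If it kills
all twists of $K$, the filtration on $h_*\cO$ then gives $K_C=0$.

\emph{The case $w\in\Z$.} By (N2) and the filtration, the graded
coordinate ring of $U\times_YY_{A_\infty}$ vanishes in negative degrees.
Modulo $p$ it is faithfully flat over $C$, so $C$ also vanishes in
negative degrees. Let $\mathcal K$ be the localizing subcategory of
those $K$ with $K_C^n=0$ for $n<w$. It contains the objects of weights
$\geq w$.

Put $\mathcal Q=h_*\cO/\cO$. Descent along $h$ writes
$R\Gamma(Y,K\{n\})/p$ as the limit of a tower with layers
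\[
 (K\otimes\mathcal Q^{\otimes m})_C^n[-m],\qquad m\geq0 .
\]
As $\mathcal Q$ has weights $\geq1$, for $K\in\mathcal K$ these layers
vanish when $m>n-w$. So the functor preserves colimits on $\mathcal K$
and vanishes for $n<w$. If $K\neq0$ and $n$ is minimal with
$K_C^n\neq0$, then only the layer $m=0$ survives. This proves
conservativity on $\mathcal K$, and hence (1).

Taking $K=\cO$ gives the first assertion of (2). For $K\in\mathcal K$,
let $K'\to K$ be the universal map from an object of weights $\geq w$.
Its cofibre lies in $\mathcal K$ and is killed by all the functors in
(1), so it is zero. Thus $\mathcal K$ consists exactly of the objects of
weights $\geq w$. A perfect graded $C$-module vanishes in low degrees,
which proves the second assertion.
\end{proof}

\begin{lemma}[Inverting $t$]\label{lem:invert}
Let $w$ be admissible, let $K\in\Dqc(\tN)$ have weights $\geq w$, and put
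$K'=K\otimes\cO_{H_0}/p$. For $r\geq0$,
\[
 \colim_mR\Gamma(N_r,K'\otimes L^{-m})\xrightarrow{\ \sim\ }
 R\Gamma\bigl((N_r)_{t\neq0},K'\bigr).
\]
\end{lemma}

\begin{proof}
The target is the cohomology of $K'[1/t]=\colim_mK'\otimes L^{-m}$.

Suppose that $w\in\Z$. The cofibre of $K'\otimes L^{-m}\to K'[1/t]$ is a
colimit of iterated extensions of the $K'|_{Y_r}\{-i\}$ with $i>m$. For
large $m$ it therefore lies in the localizing subcategory of
$\Dqc(N_r)$ generated by the $\cO_{Y_r}\{-n\}$ with $n\geq1$. Over a
semiperfectoid ring, (N2) shows that global sections modulo $(p,\cI)$
preserve colimits and kill these generators. By descent from $A_\infty$
the cofibre has no cohomology, as required.

Suppose that $w=-\infty$. Pushing forward along the affine map
$A^{\Nyg}\to P^{\Nyg}$, we may assume $A=P$. Let $Z$ be the reduction of
$H_0\cap N_r$ modulo $p$. It is a classical stack with an affine
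faithfully flat cover by an affine scheme. It suffices to show that
$Z$ has finite cohomological dimension, since then $R\Gamma(Z,-)$
preserves colimits. The finite resolution in the proof of
Proposition~\ref{prop:Y} shows that $Y_{p=0}$ has finite cohomological
dimension. The same bound holds for static $t$-power torsion sheaves on
$Z$, as these are unions of iterated extensions of sheaves on $Y_{p=0}$.
The open $Z_{t\neq0}$ is empty or a nilpotent thickening of the locus
$p=\cI=0$ in $P^\Delta$. This locus is affine over $Y_{p=0}$ through
$j_{\HT}$, so the bound also holds for static sheaves on which $t$ is
invertible. For any static sheaf $\mathcal F$, the kernel and cokernel
of $\mathcal F\to\mathcal F[1/t]$ are $t$-power torsion, and the claim
follows.
\end{proof}

For $K\in\Dqc(\tN)$ and $r\geq0$ put
\[
 \Gamma_r(K)=R\Gamma(N_{<r},K\otimes\cO_{H_0}).
\]
Then $\Gamma_0=0$, $\Gamma_1(K)=R\Gamma(Y_0,K)$ and
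$\lim_r\Gamma_r(K)=R\Gamma(H_0,K)$.

\begin{lemma}[Finite levels]\label{lem:finite}
Let $w$ be admissible. On objects of weights $\geq w$, the functor
$\Gamma_r/p$ preserves colimits, and $R\Gamma(H_0,K\{n\})=0$ for $n<w$.
The complex $R\Gamma(H_0,\cO\{n\})$ lies in degrees $\leq n$.
\end{lemma}

\begin{proof}
By excision and Lemma~\ref{lem:invert}, the fibre of
$\Gamma_{r+1}(K)/p\to\Gamma_r(K)/p$ has an exhaustive increasing
filtration with graded pieces $R\Gamma(Y_r,K'\{-m\})[-1]$ for $m\geq1$.
By Lemma~\ref{lem:divisors}(1), each piece is an extension of
\[
 R\Gamma(Y_r,K\{1-m\})/p\qquad\text{by}\qquad R\Gamma(Y_r,K\{-m\})[-1]/p .
\]
Proposition~\ref{prop:Y} gives the three assertions for these fibres.
The first then follows by induction on $r$. The other two pass to the
limit over $r$, and then hold without reduction modulo $p$ by derived
$p$-completeness.
\end{proof}

\begin{proposition}[Poles along $H_r$]\label{prop:poles}
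Let $w$ be admissible, let $K\in\Dqc(\tN)$ have weights $\geq w$, and let
$r\geq1$. Restriction to $N_{<r}$ induces an equivalence
\[
 \colim_mR\Gamma\bigl(\tN,K\otimes\cO_{H_0}(mH_r)\bigr)/p
 \xrightarrow{\ \sim\ }\Gamma_r(K)/p .
\]
\end{proposition}

\begin{proof}
Cohomology on $\tN$ is the limit of the diagram
\[
 R\Gamma(N_{<r})\to R\Gamma(N_{<r}\cap N_r)\leftarrow R\Gamma(N_r)
 \to R\Gamma(N_r\cap N_{>r})\leftarrow R\Gamma(N_{>r}).
\]
Take coefficients in $K'(mH_r)$ and pass to the colimit over $m$. The
first two terms are constant, since $H_r$ is empty on $N_{<r}$. The last
two vanish by Lemma~\ref{lem:divisors}(2). On $N_r$ the equation of
$H_r$ is $t$, so the second arrow becomes an equivalence by
Lemma~\ref{lem:invert}.
\end{proof}

\section{Ekedahl's derived equivalence}

We define the Raynaud algebra and the star product in
\S\ref{sec:raynaud}, prove the equivalence in \S\ref{sec:proof}, and
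identify the perfect objects in \S\ref{sec:perfect}.

\subsection{The Raynaud algebra and the star product}\label{sec:raynaud}

Let $\cB\subset\Dqc(\tN)$ be the thick subcategory generated by the
perfect complexes $\cO_{H_a}\{n\}$. It is stable under $\tau$.

\begin{lemma}[Stability]\label{lem:B}
The category $\cB$ is stable under duals, tensor products, and
tensoring with $\cO(\pm H_a)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:divisors}(1) gives
$\cO_{H_a}^\vee\simeq\cO_{H_a}\{-1\}[-1]$. For $a\leq b$ it shows that
$\cO_{H_a}\otimes\cO_{H_b}$ is the cofibre of a map
$\cO_{H_b}\{1\}\to\cO_{H_b}$. Finally, for $K\in\cB$ the cofibres of
$K(-H_a)\to K$ and $K\to K(H_a)$ are twists of $K\otimes\cO_{H_a}$.
\end{proof}

For $M\in\Ind(\cB)$ and $K\in\cB$, put $M(K)=\RHom(K^\vee,M)$. This is
exact in $K$ and preserves limits and colimits in $M$. It equals
$R\Gamma(\tN,K\otimes M)$ if $M\in\cB$.

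\begin{construction}[The Raynaud algebra]\label{con:R}
For $M\in\Ind(\cB)^{h\Z}$ the complex
\[
 M^n:=M(\cO_{H_a}\{n\})[n]
\]
does not depend on $a$. The functor $M\mapsto M^n$ is corepresented by
the induced object $\bigoplus_a\cO_{H_a}^\vee\{-n\}[-n]$. These objects
are compact generators, permuted by the autoequivalence $\{1\}[1]$. By
the graded form of the Schwede--Shipley theorem
\cite[Theorem~7.1.2.1]{HA}, $\Ind(\cB)^{h\Z}$ is the $\infty$-category
$D(R_A)$ of graded modules over the graded $\mathbb E_1$-ring
\[
 R_A^n=\bigoplus_{a\in\Z}\RHom_{\tN}\bigl(\cO_{H_a},\cO_{H_0}\{n\}\bigr)[n].
\]
Its multiplication is composition after translation by $\tau$. We call
$R_A$ the \emph{Raynaud algebra} of $A$. It contains elements
\[
 F:\cO_{H_a}\to\cO_{H_{a+1}},\qquad
 V:\cO_{H_{a+1}}\to\cO_{H_a},\qquad
 d:\cO_{H_a}\to\cO_{H_a}\{1\}[1].
\]
Here $F$ is restriction, $V$ is the twist by $\{1\}$ of
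$\cO(H_{a+1})/\cO\to\cO(H_a)/\cO$, and $d$ is the boundary map of
$\cO_{2H_a}\to\cO_{H_a}$. Lemma~\ref{lem:divisors}(1) gives $FV=p$.
\end{construction}

\begin{construction}[The star product and the realization]
The tensor product of $\cB$ extends to $\Ind(\cB)$, preserving colimits
in each variable. It satisfies
\begin{equation}\label{eq:day}
 (M\otimes K')(K)\simeq M(K\otimes K')\qquad(K,K'\in\cB),
\end{equation}
since this holds for $M\in\cB$. By \eqref{eq:day}, the object $\WW_A$
defined by $\WW_A(K)=R\Gamma(\tN,K)$ is a unit. So $\Ind(\cB)$ is
symmetric monoidal \cite[Corollary~5.4.4.7]{HA}. The induced product on
$D(R_A)$ is the \emph{star product} $\star$.

The inclusion of $\cB$ extends to a colimit-preserving functor
$\Ind(\cB)\to\Dqc(\tN)$. On fixed points we obtain an adjunction
\[
 \sS:D(R_A)\rightleftarrows\Dqc(A^{\syn}):\sT,
 \qquad \sT(E)(K)=R\Gamma(\tN,K\otimes E),
\]
in which $\sS$ is non-unital symmetric monoidal. We call $\sT$ the
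\emph{de Rham--Witt realization}. Thus
\[
 \sT(E)^n=R\Gamma(H_0,E\{n\})[n],\qquad \sT(\cO)=\WW_A,\qquad
 \sT(E\{1\})=\sT(E)(1)[-1].
\]
The $F$-gauge $G_n:=\sS(R_A(-n))$ is
$\bigoplus_a\cO_{H_a}^\vee\{-n\}[-n]$. Each summand has weights $\geq n$
by Lemma~\ref{lem:divisors}(1).
\end{construction}

Over a perfect field, the next formula is Ekedahl's
\cite[Proposition~I.3.2]{Eke85}.

\begin{proposition}[Normal forms]\label{prop:normal}
For $M\in D(R_A)$ there is a natural equivalence of graded complexes
\[
 M\star R_A\simeq
 \bigoplus_{j>0}\bigl(V^j(M\star1)\oplus dV^j(M\star1)\bigr)\oplus
 \bigoplus_{j\geq0}\bigl(M\star F^j\oplus M\star F^jd\bigr).
\]
The summands involving $d$ are copies of $M(-1)$, and the others are
copies of $M$. For $M=\WW_A$ this is the normal form of $R_A$. In
particular $R_A$ lies in internal degrees $\geq0$ and cohomological
degrees $\leq0$, and $\star$ preserves left bounded modules.
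\end{proposition}

\begin{proof}
By \eqref{eq:day},
$(M\star R_A)^n=\bigoplus_aM(\cO_{H_a}^\vee\otimes\cO_{H_0}\{n\})[n]$.
Each $\cO_{H_a}^\vee\otimes\cO_{H_0}$ is a module over the structure
sheaf of the smaller divisor. It suffices to show that the linear maps
\begin{align*}
 (F^j,F^jd)&:\cO_{H_0}\oplus\cO_{H_0}\{-1\}[-1]\to
   \cO_{H_{-j}}^\vee\otimes\cO_{H_0}&&(j\geq0),\\
 (V^j,dV^j)&:\cO_{H_j}\oplus\cO_{H_j}\{-1\}[-1]\to
   \cO_{H_j}^\vee\otimes\cO_{H_0}&&(j>0)
\end{align*}
are equivalences. We check this for $A=\Zp$ on the cover (N3), where the
smaller and the larger divisor are cut out by non-zero-divisors $f$ and
$fe$. The first target is $[\cO/f\xrightarrow{0}\cO/f]$, and up to units
$F^j$ and $F^jd$ are the elements $1$ in degrees $0$ and $1$. The second
target is $[\cO/fe\xrightarrow{f}\cO/fe]$. Its cohomology modules are
free over $\cO/f$ on $e$ and on $1$, and up to units these are $V^j$ and
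$dV^j$.

The bounds on $R_A$ follow from Lemma~\ref{lem:finite}. They imply that
the modules in internal degrees $\geq w$ form the localizing subcategory
generated by the $R_A(-n)$ with $n\geq w$. The last assertion follows
from this and the formula.
\end{proof}

\begin{example}[Perfect fields]\label{ex:field}
Let $A=k$. The equation of $H_0$ on $N_j$ is $p^jt$, and
$N_0\cup\dots\cup N_{r-1}$ is the genuine $r$-Nygaard stack of
\cite{Zha}. Up to regrading and Frobenius twist, Zhang's level $r$
realization is the quotient of $\bigoplus_n\Gamma_r(E\{n\})$ by a
further coordinate $u$ \cite[\S3.1]{Zha}. Restriction multiplies the
Koszul generator of $u$ by $p$, so this generator disappears in the
limit. Hence $\sT=T_{\mathrm{dRW}}$, and $G_n$ is the object of that name
in \cite[\S3.3]{Zha}. Our operators are those of \cite[\S3.2]{Zha}, which
satisfy Raynaud's relations. Since $\WW_k=W(k)$,
Proposition~\ref{prop:normal} gives $R_k=R$.
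\end{example}

\subsection{Proof of the equivalence}\label{sec:proof}

For $M\in D(R_A)$, the class $v_1$ induces maps
$M(K)/p\to M(K\{p-1\})/p$.

\begin{definition}[Complete modules]\label{def:complete}
A module $M$ is \emph{complete} if, for every $n$, the limits of $M^n$
along $p$ and along $V$ vanish, and so does the limit of
\[
 \cdots\xrightarrow{v_1}M(\cO_{H_0}\{n-p+1\})/p
 \xrightarrow{v_1}M(\cO_{H_0}\{n\})/p .
\]
The last condition is automatic if $M$ is left bounded or $A$ is an
$\Fp$-algebra. We write $\widehat D(R_A)$ for the full subcategory of
complete modules.
\end{definition}

\begin{lemma}[Realizations are complete]\label{lem:complete}
For every $F$-gauge $E$, the module $\sT(E)$ is complete.
\end{lemma}

\begin{proof}
Cohomology is a limit over test rings, on each of which $p$ is nilpotent
and $v_1$ is nilpotent modulo $p$. This gives the conditions for $p$ and
$v_1$. Up to shift, the limit along $V$ is
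$\lim_r\lim_aR\Gamma(N_{<r},E\{n\}\otimes\cO_{H_a})$. It vanishes because
$H_a$ is empty on $N_{<r}$ for $a\geq r$.
\end{proof}

By Lemma~\ref{lem:B}, for $r\geq1$ we can define
\[
 \Phi_r(M)^n=\colim_mM\bigl(\cO_{H_0}\{n\}(mH_r)\bigr).
\]
The inclusions $H_{r+1}\subset H_r$ make these complexes a tower under
$M(\cO_{H_0}\{n\})$. The unit $M\to\sT\sS M$, followed by restriction to
$N_{<r}$, gives a map of towers
\begin{equation}\label{eq:Phi}
 \Phi_r(M)^n\longrightarrow\Gamma_r\bigl((\sS M)\{n\}\bigr).
\end{equation}

\begin{lemma}[Finite reductions]\label{lem:reduction}
If $w$ is admissible and $M$ lies in internal degrees $\geq w$, then
$\sS M$ has weights $\geq w$, and \eqref{eq:Phi} is an equivalence
modulo $p$.
\end{lemma}

\begin{proof}
Such modules are generated under colimits and shifts by the $R_A(-i)$
with $i\geq w$. This gives the first assertion. Both sides of
\eqref{eq:Phi} make sense for objects of $\Ind(\cB)$. Modulo $p$ they
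preserve colimits of objects whose images in $\Dqc(\tN)$ have weights
$\geq w$, by Lemma~\ref{lem:finite}. So we may take $M=R_A(-i)$, and
then replace it by one of its summands
$\cO_{H_a}^\vee\{-i\}[-i]\in\cB$. For this object the assertion is
Proposition~\ref{prop:poles}.
\end{proof}

\begin{lemma}[The limit over $r$]\label{lem:tower}
If $M$ is complete, then $M(\cO_{H_0}\{n\})\to\lim_r\Phi_r(M)^n$ is an
equivalence modulo $(p,v_1)$.
\end{lemma}

\begin{proof}
For $K\in\cB$ put
$\overline M(K)=M(K\otimes\cO_{H_0}\{n\}\otimes\cO/(p,v_1))$. We must
show that the tower $\colim_m\overline M(\cO(mH_r)/\cO)$ has limit zero.
It is an extension of the tower
\[
 C_r=\colim_{m\geq1}\overline M\bigl(\cO(mH_r)/\cO(H_r)\bigr)
 \qquad\text{by the tower}\qquad B_r=\overline M\bigl(\cO(H_r)/\cO\bigr).
\]

\emph{Simple poles.} The $\cO(H_r)/\cO$ form a tower of
$\cO_{H_0}$-modules. By Lemma~\ref{lem:divisors}(1), tensoring this
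tower with $\cO(-H_0)$ amounts to twisting it by $\{1\}$. So $(B_r)$ is
built by finitely many cofibres from the towers
$M(\cO(H_r)/\cO\otimes\cO\{i\})$. Up to shift, each of these is
$\cdots\xrightarrow{V}M^{i-1}\xrightarrow{V}M^{i-1}$. Hence
$\lim_rB_r=0$.

\emph{Higher poles.} Put $K_m=\cO(mH_{r+1})/\cO(H_{r+1})$. Since
$H_r=H_{r+1}+D_r$, the transition map factors, compatibly with $m$, as
\[
 K_m\longrightarrow K_m(D_r)\longrightarrow\cO(mH_r)/\cO(H_r).
\]
The first arrow is multiplication by the section of $\cO(D_r)$. The
$K_m$ vanish on $N_{\leq r}$, and on objects with this property
restriction to $N_{>r}$ is fully faithful. By
Lemma~\ref{lem:divisors}(3), the first arrow is therefore null after
tensoring with $\cO/(p,v_1)$, as a map of systems indexed by $m$. So
$C_{r+1}\to C_r$ is null, and $\lim_rC_r=0$.
\end{proof}

\begin{lemma}[Conservativity]\label{lem:conservative}
For admissible $w$, the functor $\sT$ is conservative on $F$-gauges of
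weights $\geq w$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:poles} for $r=1$ gives a natural equivalence
\begin{equation}\label{eq:modV}
 \Phi_1(\sT E)^n/p\simeq R\Gamma(Y,E\{n\})/p .
\end{equation}
If $\sT E=0$, then $E|_Y=0$ by Proposition~\ref{prop:Y}. So
$j_{\HT}^*E$ vanishes modulo $\cI$, and hence vanishes. The gluing gives
$j_{\dR}^*E=0$. Thus on $A^{\Nyg}$ both $E/t$ and $E[1/t]$ vanish, and
$E=0$.
\end{proof}

\begin{theorem}[Ekedahl's derived equivalence]\label{thm:main}
For admissible $w$, the functor $\sT$ is an equivalence from $F$-gauges
of weights $\geq w$ to complete modules in internal degrees $\geq w$.
The inclusion $\widehat D^{\lb}(R_A)\subset D^{\lb}(R_A)$ has a left
adjoint $M\mapsto\widehat M$, and
\[
 \sT:\Dqc^{\lb}(A^{\syn})\xrightarrow{\ \sim\ }\widehat D^{\lb}(R_A)
\]
is symmetric monoidal for
$M\mathbin{\widehat\star}N=\widehat{M\star N}$. It carries pullback along
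$A\to A'$ to the completion of $R_{A'}\otimes_{R_A}-$. For $F$-finite
rings these statements hold without left boundedness.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:finite} and~\ref{lem:reduction}, both adjoints
respect the bound $w$. Let $M$ be complete. By
Lemmas~\ref{lem:reduction} and~\ref{lem:tower}, the unit $M\to\sT\sS M$
is an equivalence modulo $(p,v_1)$. Its cofibre is complete by
Lemma~\ref{lem:complete}. So the cofibre vanishes modulo $p$, and hence
vanishes. Applying this to $M=\sT E$ and using a triangle identity, we
see that $\sT$ carries the counit $\sS\sT E\to E$ to an equivalence. By
Lemma~\ref{lem:conservative} the counit is an equivalence. This proves
the first assertion.

It follows that $\sS$ is a localization and that $\widehat M=\sT\sS M$
is the required left adjoint. The functor $\sS$ is non-unital symmetric
monoidal, and $\sS(\WW_A)=\sS\sT(\cO)\simeq\cO$. So it is symmetric
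monoidal \cite[Corollary~5.4.4.7]{HA}. Hence completion is compatible
with $\star$, and the induced equivalence is symmetric monoidal.
Finally, $\sS$ commutes with base change because the $\cO_{H_a}\{n\}$ do.
\end{proof}

\subsection{Perfect $F$-gauges}\label{sec:perfect}

For a complete left bounded module $M$, let $M/V$ be the degreewise
$p$-completion of $\Phi_1(M)$. This is the analogue of the derived
quotient by Verschiebung in \cite{AN}. It is a graded module over the
graded commutative algebra $\WW_A/V$. By \eqref{eq:modV}, restriction to
$Y$ gives $(\sT E/V)^n\simeq R\Gamma(Y,E\{n\})$, compatibly with
products.

\begin{definition}[Coherent modules]\label{def:coherent}
A module $M\in\widehat D^{\lb}(R_A)$ is \emph{coherent} if
\begin{enumerate}
\item $M/V$ is dualizable among $p$-complete left bounded graded
$\WW_A/V$-modules, and
\item for every map $A\to k$ to a perfect field of characteristic $p$,
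the completion of $R_k\otimes_{R_A}M$ is cohomologically bounded.
\end{enumerate}
\end{definition}

\begin{theorem}[Perfect $F$-gauges and coherent modules]
\label{thm:perfect}
Perfect $F$-gauges are left bounded. A left bounded $F$-gauge $E$ is
perfect if and only if $\sT E$ is coherent.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:Y}(2). Consider
the symmetric monoidal pullback from $p$-complete left bounded graded
$\WW_A/V$-modules to objects of $\Dqc(Y)$ with weights bounded below. Its
right adjoint is $K\mapsto(R\Gamma(Y,K\{n\}))_n$, and the unit is an
equivalence on free modules of rank one. By Proposition~\ref{prop:Y}(1)
the pullback is an equivalence. So condition (1) says that $E|_Y$ is
perfect. Given this, condition (2) says that every pullback $E_k$ is
perfect, by \eqref{eq:zhang} and Example~\ref{ex:field}. Perfect
$F$-gauges satisfy both conditions.

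Conversely, suppose that both hold. Then $j_{\HT}^*E$ is perfect modulo
$\cI$, hence perfect, and so is $j_{\dR}^*E$. Let $C$ be the Rees algebra
of the Nygaard filtration on $\Delta_{A_\infty}$, reduced modulo
$(p,\xi_0)$. By flat descent and nilpotence, it suffices to show that
the graded $C$-module $N$ defined by $E$ is perfect. We know that $N/t$
and $N[1/t]$ are perfect.

Let $\widehat C$ and $\widehat N$ be the $t$-completions in graded
modules. Then $\widehat N$ is perfect over $\widehat C$, by the usual
lifting of homogeneous generators and idempotents from $N/t$. Consider
the map of perfect $\widehat C[1/t]$-modules
\[
 \alpha:N[1/t]\otimes_C\widehat C\longrightarrow\widehat N[1/t].
\]
Its formation commutes with maps of semiperfectoid rings
$A_\infty\to B$. Indeed, the base change of $\widehat N$ is perfect,
hence complete, and it has the correct reduction modulo $t$.

By (N2), $C/t$ vanishes in negative degrees and
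$\pi_0(C/t)^0=\pi_0(A_\infty)/p$. So
$\widehat C[1/t]=\widehat C^0[t^{\pm1}]$, and the cofibre of $\alpha$ is
given by a perfect $\widehat C^0$-module. By completeness, the kernel of
$\pi_0\widehat C^0\to\pi_0(A_\infty)/p$ lies in the Jacobson radical.
Each closed point of $\Spec\pi_0\widehat C^0$ therefore comes from a
surjection $A_\infty\to k$ onto a field, which is necessarily perfect.
Since $E_k$ is perfect, $\alpha$ is an equivalence at that point. By
Nakayama's lemma, $\alpha$ is an equivalence.

Thus $N\otimes_C\widehat C\to\widehat N$ is an equivalence modulo $t$ and
after inverting $t$, so it is an equivalence. Hence $N$ becomes
dualizable over $\widehat C$ and over $C[1/t]$. By the Beauville--Laszlo
equivalence
$D(C)\simeq D(\widehat C)\times_{D(\widehat C[1/t])}D(C[1/t])$ of
symmetric monoidal $\infty$-categories \cite[\S7.4]{SAG}, $N$ is
perfect.
\end{proof}

\section{Multiplicative structures in characteristic $p$}

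In this section $A$ is an animated $\Fp$-algebra, $R$ is the Raynaud ring
of $\Fp$, and $f:A^{\syn}\to\Fp^{\syn}$ is the structure map. We show
that $F$-gauges over $A$ are modules over $f_*\cO$, and identify this
algebra under \eqref{eq:zhang}. Recall that Ekedahl's product $M\star N$
of graded $R$-modules corepresents the bilinear pairings $(x,y)\mapsto xy$
satisfying
\begin{equation}\label{eq:bilinear}
\begin{aligned}
 F(xy)&=Fx\cdot Fy,&\qquad V(x\cdot Fy)&=Vx\cdot y,\\
 V(Fx\cdot y)&=x\cdot Vy,& d(xy)&=dx\cdot y+(-1)^{|x|}x\cdot dy.
\end{aligned}
\end{equation}
Its derived functor makes $D(R)$ symmetric monoidal, and completion is a
symmetric monoidal localization \cite[\S3.2]{LY}.

\begin{proposition}[Modules over $F$-gauge cohomology]\label{prop:modules}
The functor $f_*$ induces a symmetric monoidal equivalence
$\Dqc^{\lb}(A^{\syn})\simeq\Mod_{f_*\cO}(\Dqc^{\lb}(\Fp^{\syn}))$. If $A$
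is $F$-finite, this holds without left boundedness.
\end{proposition}

\begin{proof}
Let $w$ be admissible and let $E$ have weights $\geq w$. Since $\sS$
commutes with base change, $\sT(f_*E)$ is the restriction of $\sT(E)$ to
$R_{\Fp}$. By Theorem~\ref{thm:main} for the $F$-finite ring $\Fp$, the
object $f_*E$ has weights $\geq w$. Applying \eqref{eq:modV} over both
rings gives
\begin{equation}\label{eq:push}
 R\Gamma(Y_{\Fp},f_*E\{n\})/p\simeq R\Gamma(Y_A,E\{n\})/p .
\end{equation}
By Proposition~\ref{prop:Y}, $f_*$ is therefore conservative and
preserves colimits on objects of weights $\geq w$.

The projection map $f_*E\otimes E'\to f_*(E\otimes f^*E')$ is an
equivalence for perfect $E'$. Over $\Fp$, the object $G_n$ is a
sequential colimit of perfect $F$-gauges of weights $\geq n-1$
\cite[\S\S3.1, 3.3]{Zha}. By Theorem~\ref{thm:main}, the $G_n$ with
$n\geq w$ generate the $F$-gauges of weights $\geq w$. So the projection
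formula holds for all such $E'$.

If the right adjoint of a symmetric monoidal functor of presentable
stable $\infty$-categories has these three properties, then it
identifies the target with modules over the image of the unit
\cite[Proposition~5.29]{MNN}. Apply this with $w=0$ and twist, or with
$w=-\infty$ if $A$ is $F$-finite.
\end{proof}

\begin{lemma}[The de Rham--Witt complex]\label{lem:dRW}
There is a natural equivalence
$T_{\mathrm{dRW}}(f_*\cO)\simeq LW\Omega_A$ of commutative algebras in
$\widehat D(R)$. If $A$ is a filtered colimit of smooth $\Fp$-algebras,
both sides are $W\Omega_A$.
\end{lemma}

\begin{proof}
First let $A$ be smooth, and put $B=T_{\mathrm{dRW}}(f_*\cO)$. By
\cite[\S3.5]{Zha}, $B$ is naturally $W\Omega_A$ as an $R$-module. It is
static, so its algebra structure amounts to a product satisfying
\eqref{eq:bilinear}. By the comparison with Hodge-filtered de Rham
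cohomology \cite[Theorem~3.3.5]{Bha}, the differential graded algebra
$B/(VB+dVB)$ is naturally $\Omega_A^\bullet$. The two resulting
identifications of $B^0/VB^0$ with $A$ differ by a natural automorphism
of $A$, and such an automorphism commutes with Frobenius. Hence
$Fx\equiv x^p$ modulo $VB^0$ for the product on $B$. So $B$ is a strict
Dieudonn\'e algebra \cite[\S3.4]{BLM}. The universal property of
\cite[\S4.1]{BLM} gives a natural algebra map $W\Omega_A\to B$. It is an
isomorphism at level one, hence an isomorphism \cite[\S2.7]{BLM}.

For general $A$, the complex $\gr^n_{\Nyg}\Delta_A$ has a finite
filtration with graded pieces $\wedge^iL_{A/\Fp}[-i]$ for
$0\leq i\leq n$ \cite[\S5]{BL1}. As a functor of $A$, it therefore
preserves sifted colimits and satisfies flat descent. By (N2) it agrees
with $R\Gamma(Y_A,\cO\{n\})$ on semiperfect rings. By descent from such
rings, the two functors agree for all $A$. Now \eqref{eq:push} shows
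that $A\mapsto f_*\cO$ preserves sifted colimits. So this functor is
left Kan extended from polynomial rings, which proves the first
assertion. If $A$ is a filtered colimit of smooth algebras $A_i$, the
completed colimit of the $W\Omega_{A_i}$ is
$\lim_r\colim_iW_r\Omega_{A_i}=W\Omega_A$.
\end{proof}

Combining these two results with \eqref{eq:zhang} gives the first part
of Theorem~\ref{B}.

\begin{theorem}[De Rham--Witt modules]\label{thm:charp}
The functor $T_{\mathrm{dRW}}\circ f_*$ induces a symmetric monoidal
equivalence
$\Dqc^{\lb}(A^{\syn})\simeq\Mod_{LW\Omega_A}(\widehat D^{\lb}(R))$. If
$A$ is $F$-finite, this holds without left boundedness. \qed
\end{theorem}

The next statement applies to regular noetherian $\Fp$-algebras by
Popescu's theorem.

\begin{proposition}[The classical ring]\label{prop:regular}
Let $A$ be a filtered colimit of smooth $\Fp$-algebras. Then
$\Mod_{LW\Omega_A}(\widehat D(R))$ is the full subcategory of the derived
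$\infty$-category of graded $\mathcal R_A$-modules on the objects that
are complete over $R$.
\end{proposition}

\begin{proof}
We have $LW\Omega_A=W\Omega_A$, and completion is a symmetric monoidal
localization. So it suffices to identify $\Mod_{W\Omega_A}(D(R))$. This
category has compact generators $W\Omega_A\star^LR(-n)$. By
\cite[Proposition~I.3.2]{Eke85}, $M\star R$ is naturally a direct sum of
copies of $M$ and $M(-1)$ as a graded group. So $-\star R$ is exact and
the generators are static. The category is therefore the derived
$\infty$-category of its heart. An object of the heart is a graded
$R$-module with a unital associative action of $W\Omega_A$ satisfying
\eqref{eq:bilinear}. These four identities are the relations
\eqref{eq:relations}.
\end{proof}

\section{Unbounded weights}

We prove Theorem~\ref{C} by constructing a nonzero complex without
cohomology on a classifying stack and pushing it forward to $A^{\syn}$.

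\begin{proposition}[An acyclic complex]\label{prop:acyclic}
Let $\kappa$ be a field of characteristic $p$, let $J$ be an infinite
set, and put $\cG=(\Ga^\sharp)^J$ over $\kappa$. There is a nonzero
$K\in\Dqc(B\cG)$ with $R\Gamma(B\cG,K)=0$.
\end{proposition}

\begin{proof}
By the divided power Poincar\'e lemma, $H^*(B\cG,\cO)$ is the exterior
algebra on classes $e_i$ of degree one, for $i\in J$. By flat descent,
$\Dqc(B\cG)$ is left complete. Choose pairwise disjoint subsets
$J_{m,j}\subset J$ of cardinality $m+j$, for $m,j\geq1$. Let
$\omega_{m,j}\in H^{m+j}(B\cG,\cO)$ be the product of the $e_i$ with
$i\in J_{m,j}$, and put $J_m=\bigcup_jJ_{m,j}$. Define $K_0=\cO$ and
\[
 K_m=\operatorname{fib}\Bigl(K_{m-1}\xrightarrow{(\omega_{m,j})_j}
 \prod_{j\geq1}K_{m-1}[m+j]\Bigr).
\]
Inductively $K_{m-1}$ lies in degrees $\leq0$, so by left completeness
the product is also the direct sum. It follows that $K_m$ is pulled back
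from the classifying stack of $(\Ga^\sharp)^{J_1\cup\dots\cup J_m}$, and
that the fibre of $K_m\to K_{m-1}$ lies in degrees $\leq-m$. So
$K=\lim_mK_m$ has $\mathcal H^0(K)=\cO$, and $K\neq0$. It remains to show
that $K_m\to K_{m-1}$ is zero on $H^*(B\cG,-)$. For this it suffices to
show that no nonzero class in $H^*(B\cG,K_{m-1})$ is killed by all the
$\omega_{m,j}$.

Put $\cG'=(\Ga^\sharp)^{J\setminus J_m}$, and let $\Lambda^s$ be the
$s$-th exterior power of the span of the $e_i$ with $i\in J_m$. For
$K'\in\Dqc(B\cG')$ there is a natural equivalence
\[
 R\Gamma(B\cG,K')\simeq\prod_{s\geq0}
 R\Gamma(B\cG',K'\otimes_\kappa\Lambda^s)[-s],
\]
under which $\omega_{m,j}$ acts through the maps
$\Lambda^s\to\Lambda^{s+m+j}$. For $K'$ bounded below this is the
K\"unneth formula, and the general case follows by passing to the limit
over truncations. A monomial of degree $s$ is disjoint from one of
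$J_{m,1},\dots,J_{m,s+1}$. Hence
\[
 (\omega_{m,1},\dots,\omega_{m,s+1}):\Lambda^s\longrightarrow
 \bigoplus_{j=1}^{s+1}\Lambda^{s+m+j}
\]
is injective, and so split injective. Therefore a class whose $s$-th
component is nonzero is not killed by all of
$\omega_{m,1},\dots,\omega_{m,s+1}$. Apply this to $K'=K_{m-1}$.
\end{proof}

\begin{theorem}[Necessity of $F$-finiteness]\label{thm:sharp}
If $\sT$ is conservative on $\Dqc(A^{\syn})$, then every residue field of
$\pi_0(A)/p$ is $F$-finite. If moreover $\pi_0(A)/p$ is a Nagata ring,
then $A$ is $F$-finite.
\end{theorem}

\begin{proof}
Suppose that a residue field $\kappa$ has an infinite $p$-basis, indexed
by $J$. Consider the Hodge point $\Spec\Fp\to B\Gm\to\Fp^{\Nyg}$. Over
it, $\Ga^{\Nyg}$ is the trivial square-zero extension
$\Ga\oplus B\Ga^\sharp$ \cite[\S\S2.5, 3.3]{Bha}. Since $L_{\kappa/\Fp}$
is free on $J$, the fibre of $\kappa^{\Nyg}$ over this point is the stack
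$B\cG$ of Proposition~\ref{prop:acyclic}.

Coordinates $P\to A$ as in Construction~\ref{con:coordinates} are also
coordinates for $\kappa$, because $1/x=x^{p-1}/x^p$. So $\kappa^{\Nyg}$
and $A^{\Nyg}$ are both affine over $P^{\Nyg}$, and $B\cG\to A^{\Nyg}$ is
affine. It factors through $Y$ and misses both copies of $A^\Delta$.
Hence the composite $h:B\cG\to A^{\syn}$ is affine as well, and
$E=h_*K$ is nonzero for the complex $K$ of
Proposition~\ref{prop:acyclic}. The twists $\cO\{n\}$ are trivial on
$B\cG$, and $G_n$ has weights $\geq n$. So $h^*G_n$ lies in the
localizing subcategory generated by $\cO$. Therefore
\[
 \sT(E)^n=\RHom(G_n,h_*K)=\RHom(h^*G_n,K)=0
\]
for all $n$, and $\sT$ is not conservative.

Now let $B=\pi_0(A)/p$ be a Nagata ring with $F$-finite residue fields.
For each prime $\mathfrak p$, the ring $(B/\mathfrak p)^{1/p}$ lies in
the integral closure of $B/\mathfrak p$ in a finite extension of its
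fraction field, so it is finite over $B$. As $B$ has a finite filtration
with graded pieces of the form $B/\mathfrak p$, its Frobenius is finite.
\end{proof}

Together with Theorem~\ref{thm:main}, this proves Theorem~\ref{C}.

\end{document}
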